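\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

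\numberwithin{equation}{section}

\begin{document}

\title[Rational representations detect conjugacy]{Rational representations detect conjugacy of elements and of reductive subgroups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Steinberg conjectured that an element of a semisimple algebraic group is determined up to conjugacy by its Jordan forms in the irreducible rational representations. Korhonen disproved this, and left open the version in which all rational representations are allowed. We prove that version in a stronger form: every connected reductive group $G$ in characteristic $p>0$ has an embedding $G \rightarrow \GL(V)$ under which no two conjugacy classes of $G$ fuse. We deduce this from a theorem on subgroups which fails in characteristic zero. It shows that in characteristic $p$, a connected reductive subgroup $H$ of any linear algebraic group is determined up to conjugacy by the function $V \mapsto \dim V^H$, and that these functions are linearly independent. Along the way we give a short elementary proof, uniform in the type and the characteristic, that there are finitely many unipotent classes and nilpotent orbits.
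\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $K$ of characteristic $p \geq 0$. In his 1966 ICM address, Steinberg conjectured that the conjugacy class of an element in a semisimple algebraic group over $K$ can be read off from its Jordan forms in the irreducible rational representations \cite[Problem (4)]{StICM}. This holds for semisimple elements \cite[6.6]{StReg} and for $p=0$ \cite[Theorem 3]{StConj}. Korhonen \cite{Kor} found that it fails for $\Sp_{10}(K)$ when $p=2$, and singled out the following weaker statement \cite[Conjecture 1.3]{Kor}.

\begin{conjecture}\label{conj}
Let $G$ be a semisimple algebraic group over $K$ and let $a,a' \in G$. If $a$ and $a'$ have the same Jordan form in every rational representation of $G$, then they are conjugate in $G$.
\end{conjecture}

For unipotent elements, the computations of Lawther \cite{Law} and Korhonen \cite{Kor} confirm this for exceptional groups and for simple groups of rank at most $5$, apart from a few pairs of classes in characteristic $2$. The pair in $\Sp_{10}(K)$ is among those left undecided.

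The aim of this paper is to prove Conjecture \ref{conj}. In view of Steinberg's result we need only consider $p>0$, where we show that one representation suffices, and that only the dimensions of eigenspaces are needed (Theorem \ref{thm:single}).

\begin{theorem}\label{thm:A}
Let $G$ be a connected reductive group in characteristic $p>0$. There is a closed embedding $f: G \rightarrow \GL(V)$ such that the following are equivalent for all $a,a' \in G$:
\begin{enumerate}[\normalfont (i)]
\item $a$ and $a'$ are conjugate in $G$;
\item $f(a)$ and $f(a')$ are conjugate in $\GL(V)$;
\item $\dim \Ker(f(a)-c) = \dim \Ker(f(a')-c)$ for all $c \in K$.
\end{enumerate}
\end{theorem}

We also determine, for an arbitrary linear algebraic group, which elements have the same Jordan form in all rational representations (Theorem \ref{thm:elements}).

These results come from a theorem about subgroups. The \emph{dimension datum} of a closed subgroup $H \leq G$ is the function $d_H: V \mapsto \dim V^H$ on finite-dimensional rational $G$-modules. Two questions about it have been studied at length in characteristic zero, partly because of their role in Langlands' program \cite{Lan}: does $d_H$ determine $H$, and are distinct dimension data linearly independent? Both answers are negative, even for connected reductive $H$. Larsen and Pink \cite{LP} showed that $d_H$ determines a connected semisimple $H$ up to isomorphism but not up to conjugacy. An, Yu and Yu \cite{AYY} found non-isomorphic connected reductive subgroups with the same dimension datum, as well as linear relations, and Yu \cite{Yu} classified such coincidences. In positive characteristic none of this happens (Theorem \ref{thm:independence}).

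\begin{theorem}\label{thm:B}
Let $G$ be a linear algebraic group in characteristic $p>0$. Call a closed subgroup $H \leq G$ \emph{admissible} if
\begin{enumerate}[\normalfont (a)]
\item $H$ is connected and $G/H$ is affine, or
\item $H = PD$, where $P$ is a finite normal $p$-subgroup of $H$ and $D$ is a diagonalizable subgroup with $D/D^\circ$ cyclic.
\end{enumerate}
Then the dimension data of pairwise non-conjugate admissible subgroups are linearly independent over $\mathbb{Q}$. In particular, two connected reductive subgroups with the same dimension datum are conjugate.
\end{theorem}

For finite $G$, this is the linear independence of permutation modules that goes back to Conlon \cite{Con}. A further consequence of Theorem \ref{thm:B} is the analogue of Conjecture \ref{conj} for homomorphisms from a connected reductive group into $G$ (Theorem \ref{thm:homs}), which is again false in characteristic zero.

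The proof of Theorem \ref{thm:B} has three steps. A theorem of Auslander turns a relation between dimension data into a $G$-module isomorphism between two coordinate rings. We then use the Brauer quotient, as Brou\'e \cite{Bro} does for permutation modules, to pass to the fixed points of a unipotent subgroup. Here a module isomorphism need not respect products, and the Brauer quotient need not be reduced. Both difficulties are overcome by observing that the isomorphism preserves the subspace of $p^r$-th powers, which is the space of invariants of a Frobenius kernel. What remains is a question about diagonalizable groups, which characters can answer.

For a unipotent element $u$, Theorem \ref{thm:B} recovers only the subgroup $\langle u \rangle$, so we also need to know that its generators are conjugate. We obtain this in Section \ref{sec:unipotent} from an argument of independent interest. Steinberg had noted that his conjecture would imply that the number of unipotent classes is finite. Finiteness was proved by Richardson \cite{Ric} in good characteristic, and in general by Lusztig \cite{Lus} using Deligne--Lusztig theory. No other uniform proof was known at the time of \cite{Kor}. For nilpotent orbits in the Lie algebra and its dual in bad characteristic, the proofs known to us proceed by classification \cite{HS, LS, Xue}. Theorem \ref{thm:finite} proves all these finiteness statements, and the dimension formula for Springer fibres \cite{StDes, Spa}, by one dimension count. For these statements it is only the proof that is new.

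No classification of conjugacy classes and no computer calculation is used in this paper.

\section{Notation}

From now on $p>0$, except that Lemma \ref{lemma:hyperbolic} and Theorem \ref{thm:finite} also allow $p=0$. The letter $q$ stands for a power of $p$. Varieties are reduced but may be reducible. Groups are linear algebraic groups over $K$, not necessarily connected; subgroups are closed and modules are rational. Modules denoted by $V$ or $E$ are finite-dimensional. We write $Y^H$ for the set of fixed points of $H$ on $Y$. The \emph{size} of a group $H$ is the pair $(\dim H, |H/H^\circ|)$, ordered lexicographically, so a proper subgroup has smaller size.

For $H \leq G$, Frobenius reciprocity gives
\begin{equation}\label{eq:reciprocity}
\Hom_G(V^*, K[G/H]) \cong (K[G/H] \otimes V)^G \cong V^H.
\end{equation}
For a variety $Y$, we denote by $K[Y]^{[q]}$ the subalgebra of $q$-th powers in $K[Y]$. For a module $E$ with a chosen basis, $E^{[q]}$ is the module obtained by raising all matrix entries to the $q$-th power. Raising coordinates to the $q$-th power is an equivariant semilinear bijection $E \rightarrow E^{[q]}$, so $d_H(E^{[q]}) = d_H(E)$.

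We say that a diagonalizable group $D$, with character group $X(D)$, is \emph{of cyclic type} if $D/D^\circ$ is cyclic. Equivalently, some irreducible closed subset $Z \subseteq D$ generates a dense subgroup. Distinct characters of $D$ have distinct restrictions to such a $Z$. Hence any finite set of characters takes pairwise distinct values at every point of some non-empty open subset of $Z$.

We will use the following standard facts.
\begin{enumerate}[(F1)]
\item Suppose that $H^\circ$ is reductive. If $H$ acts on an affine variety, then disjoint closed $H$-stable subsets are separated by invariant functions. If $H \leq G$, then $G/H$ is affine. See \cite[Appendix to Chapter 1]{MFK}.
\item Let $H$ be connected, and let $U$ be the unipotent radical of a Borel subgroup $B$ of $H$. Then $N_H(U)=B$, and every unipotent subgroup of $H$ is conjugate to a subgroup of $U$ \cite[23.1, 30.4]{Hum}.
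\item Let $s \in G$ be semisimple. Its conjugacy class is closed. If $s$ normalizes a connected unipotent subgroup $R$, then every element of $R$ has the form $xsx^{-1}s^{-1}z$ with $x \in R$ and $z \in C_R(s)$ \cite[9.2, 9.3]{Bor}.
\item Let $G$ be connected reductive and let $a=su$ be a Jordan decomposition. Then $C_G(s)^\circ$ is reductive and contains $u$ \cite[11.12, 13.19]{Bor}.
\end{enumerate}

\section{Unipotent classes}\label{sec:unipotent}

We start with a general inequality. The degeneration in its proof is the one studied by Drinfeld in \cite{Dri}.

\begin{lemma}\label{lemma:hyperbolic}
Let $\mathbb{G}_m$ act on an irreducible affine variety $X$ with at least one fixed point. Let $X^+$ and $X^-$ be the sets of $x \in X$ for which $t \cdot x$ has a limit as $t \rightarrow 0$ and as $t \rightarrow \infty$, respectively. Then $X^{\pm}$ are closed and $\dim X \leq \dim X^+ + \dim X^-$.
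\end{lemma}

\begin{proof}
Embed $X$ as a closed stable subset of a $\mathbb{G}_m$-module, and write $x_n$ for the component of weight $n$ of a vector $x$. Then $X^+$ is defined in $X$ by $x_n=0$ for $n<0$, and $X^-$ by $x_n=0$ for $n>0$. Let $\Gamma \subseteq \mathbb{A}^1 \times X \times X$ be the closure of $\{(t,x,t \cdot x) : t \neq 0\}$. It is irreducible of dimension $\dim X+1$, and its points $(t,x,y)$ satisfy
$$y_n = t^n x_n \quad (n>0), \qquad x_n = t^{-n} y_n \quad (n<0).$$
So the fibre of $\Gamma$ over $t=0$ lies in $X^+ \times X^-$. This fibre contains $(x,x)$ for any fixed point $x$. Being non-empty, it has dimension $\dim X$ by the principal ideal theorem.
\end{proof}

For the remainder of this section $G$ is connected reductive. Choose a Borel subgroup $B=UT$ with unipotent radical $U$ and maximal torus $T$. Let $\nu = \dim U$, and let $W$ be the Weyl group, with length function $\ell$ and longest element $w_0$. Let $\lambda: \mathbb{G}_m \rightarrow T$ be the sum of the positive coroots. We treat two situations together.
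\begin{enumerate}[(I)]
\item $G$ acts on itself by conjugation. Put $\cE=U$ and $o=1$.
\item $G$ acts on a module $V$ whose non-zero weights have multiplicity one and are positive multiples of pairwise distinct roots. Let $\cE$ be the sum of the weight spaces $V_\mu$ with $\langle \mu,\lambda \rangle>0$, and put $o=0$.
\end{enumerate}
In both situations $\cE$ is closed and $B$-stable, so $\cN = G \cdot \cE$ is closed. In (I) this is the unipotent variety. Situation (II) includes $\operatorname{Lie}(G)$ and its dual, with $\cN$ the nilpotent cone. For $x \in \cN$, let $\cB_x = \{gB \in G/B : x \in g\cE\}$, a non-empty projective variety, and let $G_x$ be the stabilizer of $x$.

\begin{theorem}\label{thm:finite}
Let $p \geq 0$ and let $C = G \cdot x$ be an orbit in $\cN$. Then there exists $w \in W$ such that $C \cap \cE \cap w\cE$ is open and dense in $\cE \cap w\cE$, and
$$\dim G_x = \dim T + 2 \dim \cB_x.$$
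In particular, $G$ has at most $|W|$ orbits on $\cN$.
\end{theorem}

\begin{proof}
The variety $\cE \cap w\cE$ is a product of root subgroups in (I) and a sum of weight spaces in (II). It is irreducible of dimension at most $\nu-\ell(w)$. For a locally closed $G$-stable subset $Y \subseteq \cN$, consider Steinberg's variety of triples \cite{StDes}
$$\cZ(Y) = \{(y,b,b') : y \in Y,\ b,b' \in \cB_y\}.$$
The $G$-orbit of $(B,wB)$ in $G/B \times G/B$ has dimension $\nu+\ell(w)$, so
\begin{equation}\label{eq:triples}
\dim \cZ(Y) = \max_{w \in W} \big( \nu+\ell(w)+\dim(Y \cap \cE \cap w\cE) \big) \leq 2\nu.
\end{equation}

Let $X$ be the closure of $C$, with $\mathbb{G}_m$ acting through $\lambda$. Since $C$ meets $\cE$ and $\lambda$ contracts $\cE$ to $o$, the fixed point $o$ lies in $X$. We claim that $X^+ = X \cap \cE$. In (I) this holds because the elements of $G$ having a limit form the subgroup $B$, whose unipotent elements form $U$. In (II), an element of $X^+$ lies in $v+\cE$, where $v \in V^T \cap \cN$ is its limit. By Borel's fixed point theorem $T$ fixes a point $wB$ of $\cB_v$. Thus $v \in V^T \cap w\cE = 0$, which proves the claim.

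As $w_0$ inverts $\lambda$, we have $X^- = w_0X^+$. By Lemma \ref{lemma:hyperbolic}, some irreducible component $F$ of $X \cap \cE$ satisfies $2\dim F \geq \dim X$. This component is $B$-stable, so $Y = G \cdot F$ is a closed irreducible subset of $X$. The fibre of the surjection $G \times^B F \rightarrow Y$ over $y$ embeds in $\cB_y$. Therefore
\begin{equation}\label{eq:fibre}
\dim \cB_y \geq \nu+\dim F-\dim Y \quad \text{for all } y \in Y,
\end{equation}
and consequently
$$\dim \cZ(Y) \geq \dim Y + 2(\nu+\dim F-\dim Y) \geq 2\nu+\dim X-\dim Y.$$
By \eqref{eq:triples} this forces $Y=X$. We may thus take $y=x$ in \eqref{eq:fibre}, which gives
$$\dim \cZ(C) = \dim C+2\dim \cB_x \geq 2\nu.$$

Now apply \eqref{eq:triples} to $C$. We get $\dim C+2\dim \cB_x = 2\nu$, which is the dimension formula, and $\dim(C \cap \cE \cap w\cE) = \nu-\ell(w)$ for some $w$. Hence the locally closed set $C \cap \cE \cap w\cE$ is open and dense in $\cE \cap w\cE$. Two different orbits cannot have this property for the same $w$.
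\end{proof}

The following consequence is known from the classification of unipotent classes; see \cite{LS}.

\begin{corollary}\label{cor:rational}
Let $a=su$ be a Jordan decomposition in a connected reductive group $G$, and let $k$ be prime to $p$. Then $a$ is conjugate to $su^k$.
\end{corollary}

\begin{proof}
By (F4) it is enough to treat $s=1$. Let $C$ be the class of $u$, and choose $w$ so that $C \cap U_w$ is open and dense in the group $U_w = U \cap wUw^{-1}$. The exponent of $U_w$ is a power of $p$, so $x \mapsto x^k$ is an automorphism of the variety $U_w$. The image of $C \cap U_w$ under this map therefore meets $C$, and $u^k \in C$.
\end{proof}

\section{Coordinate rings and fixed points}

In this section and the next, $G$ is an arbitrary linear algebraic group.

\begin{lemma}\label{lemma:iso}
Let $H_1,\dots,H_m$ and $H_1',\dots,H_n'$ be subgroups of $G$ with $\sum_i d_{H_i} = \sum_j d_{H_j'}$. Put $Y = \bigsqcup_i G/H_i$ and $Y' = \bigsqcup_j G/H_j'$. Then there is an isomorphism of $G$-modules $\varphi: K[Y] \rightarrow K[Y']$, and it maps $K[Y]^{[q]}$ onto $K[Y']^{[q]}$ for every $q$.
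\end{lemma}

\begin{proof}
Write $M=K[Y]$ and $M'=K[Y']$. By \eqref{eq:reciprocity}, the spaces $\Hom_G(V,M)$ and $\Hom_G(V,M')$ have the same finite dimension for every $V$.

Express $K[G]$ as the union of a chain $E_1 \subseteq E_2 \subseteq \cdots$ of finite-dimensional submodules. Let $\mathfrak{a}_k$ be the annihilator of $E_k$ in the abstract group algebra $KG$, and put $A_k = KG/\mathfrak{a}_k$. This algebra is finite-dimensional, and its modules are rational $G$-modules. Let $M_k \subseteq M$ and $M_k' \subseteq M'$ consist of the vectors killed by $\mathfrak{a}_k$. Then $M = \bigcup_k M_k$, and $M_k \cong \Hom_G(A_k,M)$ is finite-dimensional; likewise for $M'$. For every finite-dimensional $A_k$-module $V$ we have
$$\dim \Hom_{A_k}(V,M_k) = \dim \Hom_G(V,M) = \dim \Hom_{A_k}(V,M_k').$$
By a theorem of Auslander \cite{Aus, Bon}, two finite-dimensional modules over a finite-dimensional algebra with this property are isomorphic. So the set $\Omega_k$ of isomorphisms $M_k \rightarrow M_k'$ is non-empty.

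Restriction makes $(\Omega_k)$ an inverse system. For $l \geq k$, let $R_{l,k}$ be the image of $\End_G(M_l)$ in $\End_G(M_k)$. A surjection of finite-dimensional algebras is surjective on units, so the image of $\Omega_l$ in $\Omega_k$ is a single orbit of $R_{l,k}^\times$. For fixed $k$ the algebras $R_{l,k}$ decrease, and hence stabilize. The images of the $\Omega_l$ in $\Omega_k$ are nested, so they stabilize as well. The stable images are non-empty and map onto one another. We can therefore choose a compatible sequence of isomorphisms, and their union is an isomorphism $\varphi: M \rightarrow M'$.

Let $q=p^r$ and let $G_r$ be the $r$-th Frobenius kernel of $G$. Then $K[G]^{G_r} = K[G]^{[q]}$ by \cite[I.9.5]{Jan}. A function on $G$ is invariant under right translation by $H_i$ if and only if its $q$-th power is. Hence $M^{G_r} = K[Y]^{[q]}$, and similarly for $M'$. Since $\varphi$ is also an isomorphism of $G_r$-modules, the last assertion follows.
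\end{proof}

For a finite $p$-group $Q$ and a $KQ$-module $M$, put
$$I_Q(M) = \sum_{R<Q} \Tr_R^Q(M^R) \subseteq M^Q.$$
Here $R$ runs over the proper subgroups of $Q$, and $\Tr_R^Q(v) = \sum_{x \in Q/R} xv$. The Brauer quotient of $M$ is $M^Q/I_Q(M)$. The next lemma is familiar in modular invariant theory \cite{Fle, LoP}.

\begin{lemma}\label{lemma:transfer}
Let a finite $p$-group $Q$ act on an affine variety $Y$. Every element of $I_Q(K[Y])$ vanishes on $Y^Q$. Conversely, if $e$ is a sufficiently large power of $p$, then $f^e \in I_Q(K[Y])$ for all $f \in K[Y]^Q$ vanishing on $Y^Q$.
\end{lemma}

\begin{proof}
The subspace $I = I_Q(K[Y])$ is an ideal of the finitely generated algebra $K[Y]^Q$, whose maximal ideals correspond to the orbits of $Q$ on $Y$. If $y \in Y^Q$ and $R<Q$, then $\Tr_R^Q(h)(y) = [Q:R]\,h(y) = 0$. If instead $y$ has stabilizer $R \neq Q$, choose $h \in K[Y]$ equal to $1$ at $y$ and to $0$ on the rest of the orbit of $y$. Then $\Tr_R^Q\big(\prod_{x \in R} xh\big)$ takes the value $1$ at $y$. By the Nullstellensatz, the radical of $I$ consists of the invariants vanishing on $Y^Q$, and some power of this radical lies in $I$.
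\end{proof}

We can now pass to fixed points. The subgroup $P$ below may have positive dimension.

\begin{proposition}\label{prop:localize}
Let $Y$ and $Y'$ be affine $G$-varieties, and let $\varphi: K[Y] \rightarrow K[Y']$ be an isomorphism of $G$-modules which maps $K[Y]^{[q]}$ onto $K[Y']^{[q]}$ for every $q$. Let $P \leq G$ be unipotent, and put $Z = Y^P$ and $Z' = (Y')^P$. Then for some $q$ there is an injective homomorphism of $N_G(P)$-modules $K[Z]^{[q]} \rightarrow K[Z']$.
\end{proposition}

\begin{proof}
By the descending chain condition on closed sets, there are finitely many elements $x_1,\dots,x_n \in P$ such that $Q = \langle x_1,\dots,x_n \rangle$ satisfies $Y^Q=Z$ and $(Y')^Q=Z'$. The group $P$ is nilpotent and its exponent is a power of $p$. So there is a power $m$ of $p$ such that any $2n$ elements of $P$ generate a subgroup of order dividing $m$. In particular $Q$ is finite. Choose $e$ as in Lemma \ref{lemma:transfer} for the action of $Q$ on both $Y$ and $Y'$, and put $q=me$.

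Let $h \in K[Z]$, and let $Q_1 \leq P$ have order dividing $m$. Then $h^m$ extends to a $Q_1$-invariant function on $Y$: if $\tilde{h}$ is any extension of $h$, take $\big(\prod_{x \in Q_1} x\tilde{h}\big)^{m/|Q_1|}$. We define
$$\psi(h^q) = \varphi(f^e)|_{Z'}, \qquad \text{where } f \in K[Y]^Q \text{ and } f|_Z = h^m.$$
If $f_1$ and $f_2$ are two choices of $f$, then $f_1^e-f_2^e = (f_1-f_2)^e$ lies in $I_Q(K[Y])$. Its image under $\varphi$ lies in $I_Q(K[Y'])$ and so vanishes on $Z'$. Thus $\psi$ is well defined. It is linear because $m$ and $e$ are powers of $p$ and $K$ is perfect.

Suppose that $\psi(h^q)=0$. By hypothesis $\varphi(f^e) = (f')^e$ for some $f' \in K[Y']$. The function $f'$ is $Q$-invariant and vanishes on $Z'$, because the same is true of $(f')^e$. Hence $(f')^e \in I_Q(K[Y'])$. Applying $\varphi^{-1}$ gives $f^e \in I_Q(K[Y])$, so $h=0$. Thus $\psi$ is injective.

Finally let $g \in N_G(P)$. The subgroup $Q_1 = \langle Q, g^{-1}Qg \rangle$ of $P$ has order dividing $m$, so we may take $f$ to be $Q_1$-invariant. Then $gf$ is a $Q$-invariant extension of $(gh)^m$, and
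$$\psi(g(h^q)) = \varphi(g(f^e))|_{Z'} = g\,\psi(h^q).$$
So $\psi$ is equivariant.
\end{proof}

\section{Dimension data}

We first prove Theorem \ref{thm:B} for diagonalizable subgroups. The ambient group in the application will be $N_G(P)/P$, so we cannot assume it to be connected or reductive. For this reason we include the following extension of \cite[6.6]{StReg}.

\begin{lemma}\label{lemma:semisimple}
Two semisimple elements $s,s' \in G$ with the same trace on every finite-dimensional $G$-module are conjugate.
\end{lemma}

\begin{proof}
Assume first that $G^\circ$ is reductive. By (F1) and (F3), it is enough to show that $f(s)=f(s')$ for every class function $f \in K[G]$. Choose a module $V$ having $f$ as a matrix coefficient, and let $A \subseteq \End(V)$ be the span of the image of $G$. Then $f$ comes from a linear form $\tau$ on $A$ with $\tau(xy)=\tau(yx)$. Write the images of $s$ and $s'$ in $A$ as $\sum_c c\,e_c$ and $\sum_c c\,e_c'$, where $e_c,e_c' \in A$ are the projections onto the eigenspaces.

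Taking traces on exterior powers, we see that $s$ and $s'$ have the same characteristic polynomial on every module. So $\dim e_cE = \dim e_c'E$ for all simple $A$-modules $E$, and the projective modules $Ae_c$ and $Ae_c'$ are isomorphic. This means that $e_c=xy$ and $e_c'=yx$ for some $x,y \in A$. Hence $\tau(e_c)=\tau(e_c')$ for all $c$, and $f(s)=f(s')$.

In general, let $R$ be the unipotent radical of $G^\circ$. Applying the first case to $G/R$, we may assume that $s' \in Rs$. We show that this implies conjugacy for any connected normal unipotent subgroup $R$. By induction on the derived length (first pass to $G/[R,R]$, then replace $R$ by $[R,R]$), we may take $R$ commutative. Then (F3) gives $s' = xsx^{-1}s^{-1}zs = x(sz)x^{-1}$ with $x \in R$ and $z \in C_R(s)$. As $s'$ is semisimple, $z=1$.
\end{proof}

\begin{lemma}\label{lemma:diagonalizable}
Let $D_1,\dots,D_m$ and $D_1',\dots,D_n'$ be diagonalizable subgroups of $G$ of cyclic type, with $m+n \geq 1$. If $\sum_i d_{D_i} = \sum_j d_{D_j'}$, then some $D_i$ is conjugate to some $D_j'$.
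\end{lemma}

\begin{proof}
The trivial module gives $m=n$. By symmetry we may assume that $D_1$ has the largest size among all the given subgroups. Let $\mathcal{R}$ be the Grothendieck ring of finite-dimensional $G$-modules. Formal characters define ring homomorphisms
$$\ch: \mathcal{R} \rightarrow \prod_i \Z[X(D_i)], \qquad \ch': \mathcal{R} \rightarrow \Lambda := \prod_j \Z[X(D_j')].$$
For diagonalizable $D$, the function $d_D$ extends to a linear form on $\mathcal{R}$. If $x \in \mathcal{R}$ has dual $x^*$, then $d_D(xx^*)$ is the sum of the squares of the coefficients of the image of $x$ in $\Z[X(D)]$. The hypothesis therefore gives $\Ker \ch = \Ker \ch'$.

The ring $\Lambda$ is integral over $\ch'(\mathcal{R})$. Indeed, let $E$ be a self-dual module giving a closed embedding of $G$. The weights of $D_j'$ on $E$ generate the ring $\Z[X(D_j')]$, and they are roots of the monic polynomial whose coefficients are, up to sign, the characters of the exterior powers of $E$. So each factor of $\Lambda$ is a finitely generated $\mathcal{R}$-module.

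Let $s \in D_1$. The trace of $s$ is a ring homomorphism $\mathcal{R} \rightarrow K$ which kills $\Ker \ch$, and hence factors through $\ch'(\mathcal{R})$. By integrality it extends to a homomorphism $\Lambda \rightarrow K$. Any such homomorphism is evaluation at a point $s'$ of some $D_j'$. By Lemma \ref{lemma:semisimple}, $s$ and $s'$ are conjugate. Thus every $s \in D_1$ has a fixed point on the affine variety $Y' = \bigsqcup_j G/D_j'$.

Embed $Y'$ equivariantly in a finite-dimensional $D_1$-module. Since $D_1$ is of cyclic type, we can choose $s$ outside the kernels of all the non-trivial weights of this module. Then $s$ and $D_1$ have the same fixed points on $Y'$. So $D_1$ is conjugate to a subgroup of some $D_j'$, and by the choice of $D_1$ it is conjugate to $D_j'$.
\end{proof}

Let $H$ be an admissible subgroup of $G$, as defined in Theorem \ref{thm:B}. We attach to it subgroups $P \leq S \leq H$. In case (a), $S$ is a Borel subgroup of $H$ and $P$ is the unipotent radical of $S$. In case (b), $S=H$ and $P$ is the given $p$-subgroup. In both cases the following hold.
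\begin{enumerate}[({A}1)]
\item $G/H$ is affine, and $S/P$ is diagonalizable of cyclic type.
\item $N_H(P)=S$, and every unipotent subgroup of $H$ is $H$-conjugate to a subgroup of $P$.
\item If $S \leq H' \leq G$ and $G/H'$ is affine, then $H \leq H'$.
\end{enumerate}
The first two properties follow from (F1) and (F2). The third holds because $H/S$ is complete and connected, so that the morphism $H/S \rightarrow G/H'$ is constant.

\begin{theorem}\label{thm:independence}
The dimension data of pairwise non-conjugate admissible subgroups of $G$ are linearly independent over $\mathbb{Q}$.
\end{theorem}

\begin{proof}
Suppose not. After clearing denominators and allowing repetitions, we have a non-empty relation $\sum_i d_{H_i} = \sum_j d_{H_j'}$ between admissible subgroups in which no $H_i$ is conjugate to any $H_j'$. Let $P_i \leq S_i \leq H_i$ and $P_j' \leq S_j' \leq H_j'$ be as above, and let $P$ have the largest size among all the $P_i$ and $P_j'$. Put $N=N_G(P)$. Let $I$ be the set of $i$ for which $P_i$ is conjugate to $P$, and define $J$ likewise for the $P_j'$. At least one of $I$ and $J$ is non-empty. Replacing subgroups by conjugates, we assume that $P_i=P$ for $i \in I$ and $P_j'=P$ for $j \in J$.

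We compute the fixed points of $P$ on $Y = \bigsqcup_i G/H_i$. If $P$ fixes $gH_i$, then by (A2) we can choose the representative $g$ so that $g^{-1}Pg \leq P_i$. By the choice of $P$ this is an equality, so $i \in I$ and $g \in N$. Hence $Z=Y^P$ is the disjoint union of the closed $N$-orbits $Z_i = NH_i/H_i$ for $i \in I$, and the stabilizer in $N$ of the base point of $Z_i$ is $N_{H_i}(P)=S_i$. The same description applies to the fixed point set $Z'$ of $P$ on $Y' = \bigsqcup_j G/H_j'$. By Lemma \ref{lemma:iso} and Proposition \ref{prop:localize}, there is an injection of $N$-modules $K[Z]^{[q]} \rightarrow K[Z']$ for some $q$.

The orbit map $N/S_i \rightarrow Z_i$ may be inseparable, but for a large power $q_0$ of $p$ we have
$$K[N/S_i]^{[q_0]} \subseteq K[Z_i] \subseteq K[N/S_i].$$
Indeed, $Z_i$ is the quotient of $N$ by the scheme-theoretic stabilizer, whose reduced subgroup is $S_i$. It suffices that the $q_0$-th power of every nilpotent function on this stabilizer be zero. After enlarging $q$, we thus have an injection of $N$-modules
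$$\bigoplus_{i \in I} K[N/S_i]^{[q]} \longrightarrow \bigoplus_{j \in J} K[N/S_j'].$$
Let $E$ be an $N$-module. Tensor this injection with $E^{[q]}$ and take $N$-invariants. Taking $q$-th powers gives an equivariant semilinear bijection from $K[N/S_i] \otimes E$ to $K[N/S_i]^{[q]} \otimes E^{[q]}$, so \eqref{eq:reciprocity} yields
$$\sum_{i \in I} d_{S_i}(E) \leq \sum_{j \in J} d_{S_j'}(E^{[q]}) = \sum_{j \in J} d_{S_j'}(E).$$
Exchanging $Y$ and $Y'$ gives the reverse inequality.

In particular equality holds for all $N/P$-modules $E$. By (A1) and Lemma \ref{lemma:diagonalizable}, some $S_i/P$ is conjugate in $N/P$ to some $S_j'/P$. So we may assume that $S_i=S_j'$. Then $H_i=H_j'$ by (A3), a contradiction.
\end{proof}

\begin{remark}
Some restriction on the subgroups is necessary. A connected group and its Borel subgroups have the same dimension datum, so affineness cannot be omitted in (a). If $H = (\Z/l\Z)^2$ for a prime $l \neq p$, then $l\,d_H + d_{\{1\}} = \sum_C d_C$, where $C$ runs over the subgroups of order $l$. So cyclicity cannot be omitted in (b).
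\end{remark}

\section{Proof of the conjecture}

To pass from subgroups to elements, we apply Theorem \ref{thm:independence} in a larger group. Let $D \leq G \times G$ be diagonalizable of cyclic type, with projections $\pi,\pi': D \rightarrow G$. For a $G$-module $V$ and $\chi \in X(D)$, denote by $V_\chi$ and $V_\chi'$ the $\chi$-weight spaces for the actions of $D$ through $\pi$ and $\pi'$.

\begin{lemma}\label{lemma:graph}
Let $(u,u') \in G \times G$ be a unipotent element centralizing $D$. Suppose that
\begin{equation}\label{eq:weights}
\dim (V_\chi)^u = \dim (V_\chi')^{u'} \quad \text{for all $G$-modules $V$ and all } \chi \in X(D).
\end{equation}
Then there are $g \in G$ and an integer $k$ prime to $p$ such that $gu^kg^{-1}=u'$ and $gsg^{-1}=s'$ for all $(s,s') \in D$.
\end{lemma}

\begin{proof}
Consider the admissible subgroups
$$H = \{(\pi(d)u^i, d) : d \in D,\ i \in \Z\}, \qquad H' = \{(\pi'(d)(u')^i, d) : d \in D,\ i \in \Z\}$$
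of $G \times D$. Every finite-dimensional $(G \times D)$-module is a direct sum of modules $V \otimes \chi^{-1}$. The fixed spaces of $H$ and $H'$ on such a module are $(V_\chi)^u$ and $(V_\chi')^{u'}$. So $d_H=d_{H'}$, and $H$ is conjugate to $H'$ by Theorem \ref{thm:independence}. Since $1 \times D$ is central, the conjugating element can be taken of the form $(g,1)$. Comparing semisimple elements gives $g\pi(d)g^{-1}=\pi'(d)$ for all $d \in D$. Comparing unipotent elements gives $g\langle u \rangle g^{-1} = \langle u' \rangle$.
\end{proof}

For $a \in G$ and a $G$-module $V$, let $\gamma_V(a)$ be the function which sends $c \in K$ to the dimension of the kernel of $a-c$ on $V$.

\begin{theorem}\label{thm:elements}
Let $G$ be any linear algebraic group, and let $a=su$ and $a'=s'u'$ be Jordan decompositions in $G$. The following are equivalent:
\begin{enumerate}[\normalfont (i)]
\item $a'$ is conjugate to $su^k$ for some $k$ prime to $p$;
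\item $a$ and $a'$ have the same Jordan form on every $G$-module $V$;
\item $\gamma_V(a)=\gamma_V(a')$ for every $G$-module $V$.
\end{enumerate}
If $G$ is connected reductive, these conditions hold if and only if $a$ and $a'$ are conjugate. In particular, Conjecture \ref{conj} is true.
\end{theorem}

\begin{proof}
If $k$ is prime to $p$, then $u$ and $u^k$ have the same Jordan form on each eigenspace of $s$. So (i) implies (ii), which clearly implies (iii).

Assume (iii), and let $D$ be the closure of the subgroup of $G \times G$ generated by $d=(s,s')$. A character $\chi$ of $D$ is determined by $\chi(d)$. Hence $(V_\chi)^u$ is the kernel of $a-\chi(d)$ on $V$, and $(V_\chi')^{u'}$ is the kernel of $a'-\chi(d)$. Thus \eqref{eq:weights} holds, and Lemma \ref{lemma:graph} gives (i).

The statement about reductive groups follows from Corollary \ref{cor:rational}.
\end{proof}

The next result completes the proof of Theorem \ref{thm:A}, in which only the implication from (iii) to (i) needs an argument.

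\begin{theorem}\label{thm:single}
Let $G$ be connected reductive. There is a closed embedding $G \rightarrow \GL(V)$ such that any $a,a' \in G$ with $\gamma_V(a)=\gamma_V(a')$ are conjugate in $G$.
\end{theorem}

\begin{proof}
Let $T$ be a maximal torus of $G$. For $s \in T$, the reductive group $C_G(s)^\circ$ is generated by $T$ and some root subgroups, so there are finitely many such groups. By (F4) and Theorem \ref{thm:finite}, there is a finite set $\Sigma$ of unipotent elements such that every element of $G$ is conjugate to some $su$ with $u \in \Sigma$ and $s \in C_T(u)$.

Fix $u,u' \in \Sigma$. We claim that for every closed subset $Z$ of $C_T(u) \times C_T(u')$, there is a finite set $\mathcal{F}$ of modules with the following property: if $(s,s') \in Z$ and $\gamma_E(su)=\gamma_E(s'u')$ for all $E \in \mathcal{F}$, then $su$ and $s'u'$ are conjugate. By Noetherian induction, we may assume that $Z$ is irreducible and that the claim holds for its proper closed subsets. The closed subgroup $D$ generated by $Z$ is then diagonalizable of cyclic type.

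If \eqref{eq:weights} holds for $D$, then $su$ and $s'u'$ are conjugate for all $(s,s') \in Z$ by Lemma \ref{lemma:graph} and Corollary \ref{cor:rational}, and we take $\mathcal{F}$ empty. Otherwise $\dim (E_\chi)^u \neq \dim (E_\chi')^{u'}$ for some $E$ and $\chi$. There is a non-empty open subset $Z_0 \subseteq Z$ on which the finitely many weights of the two actions of $D$ on $E$ take pairwise distinct values. For $d=(s,s') \in Z_0$, the functions $\gamma_E(su)$ and $\gamma_E(s'u')$ differ at $\chi(d)$. Adding $E$ to a set which works for $Z \setminus Z_0$ proves the claim.

Letting $u$ and $u'$ vary, we obtain modules $V_0,\dots,V_r$ such that the functions $\gamma_{V_i}(a)$ determine the conjugacy class of any $a \in G$. We may assume that $V_0$ gives a closed embedding. Choose an integer $b$ greater than every $\dim V_i$, and put $V = \bigoplus_i V_i^{\oplus b^i}$. The digits of $\gamma_V(a)(c)$ in base $b$ are the numbers $\gamma_{V_i}(a)(c)$, so $V$ has the required property.
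\end{proof}

\begin{remark}
It follows that some rational module separates the two unipotent classes of $\Sp_{10}(K)$ found in \cite{Kor}, which answers the question in \cite[Remark 5.4]{Kor}. By \cite[Theorem 5.3, Remark 5.5]{Kor}, such a module is neither semisimple nor tilting. So in general $V$ in Theorem \ref{thm:single} cannot be chosen of either kind. Our proof gives no bound on $\dim V$.
\end{remark}

We end with the corresponding result for homomorphisms.

\begin{theorem}\label{thm:homs}
Let $G$ be any linear algebraic group, let $L$ be connected reductive, and let $\rho,\rho': L \rightarrow G$ be homomorphisms of algebraic groups. If $f \circ \rho$ and $f \circ \rho'$ are equivalent for every rational representation $f: G \rightarrow \GL(V)$, then $\rho$ and $\rho'$ are conjugate under $G$.
\end{theorem}

\begin{proof}
Give $L$ a split $\F_p$-structure, with a split maximal torus $T$ and a Borel subgroup $B=UT$. Let $\pi: B \rightarrow T$ be the projection, and consider the homomorphisms $\sigma=(\rho,\pi)$ and $\sigma'=(\rho',\pi)$ from $B$ to $G \times T$. The pullbacks of any module $V \otimes \chi$ along $\sigma$ and $\sigma'$ are isomorphic. So if $F = U(\F_q)\langle t \rangle$ with $t \in T(\F_q)$, then the admissible subgroups $\sigma(F)$ and $\sigma'(F)$ have the same dimension datum, and are conjugate by Theorem \ref{thm:independence}. Hence $F$ has a fixed point on $Y = (G \times T)/\sigma'(B)$, where $B$ acts through $\sigma$.

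Embed $Y$ equivariantly in a projective space $\mathbb{P}(E)$. The $\overline{\F}_p$-points are dense in $T$ and in $U$. So we can choose $t \in T(\overline{\F}_p)$ at which the weights of $T$ on $E$ take distinct values, and then $q$ with $t \in T(\F_q)$ and $Y^{U(\F_q)} = Y^U$. For this choice $Y^F=Y^B$. Thus $\sigma(B)$ is conjugate to a subgroup of $\sigma'(B)$, and by symmetry these two groups are conjugate.

Conjugating $\sigma'$ in $G \times T$ amounts to conjugating $\rho'$ in $G$. So we may assume that $\sigma(B)=\sigma'(B)$ and, by the conjugacy of maximal tori, that $\sigma(T)=\sigma'(T)$. Then $\rho(B)=\rho'(B)$, and $\rho$ and $\rho'$ agree on $T$. By (A3) we have $\rho(L)=\rho'(L)$. The groups $(\Ker \rho)^\circ$ and $(\Ker \rho')^\circ$ coincide, since both are generated by the $L$-conjugates of $(\Ker \rho|_T)^\circ$. Factoring out this subgroup, we get two isogenies onto $\rho(L)$ which agree on a maximal torus. By the uniqueness part of the isogeny theorem \cite{StIso}, two such isogenies differ by an inner automorphism.
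\end{proof}

\begin{remark}
It is known that Theorem \ref{thm:homs} fails in characteristic zero; compare \cite{Wan}. For instance, let $\rho: \SL_3 \rightarrow \SO_8$ be the adjoint representation, and let $\rho'$ be its conjugate by the reflection in a non-singular vector of weight zero. Then $\rho$ and $\rho'$ agree on a maximal torus, so in characteristic zero they are equivalent in every representation of $\SO_8$. They are not conjugate under $\SO_8$, because the centralizer of the image of $\rho$ in $\operatorname{O}_8$ is $\{\pm 1\} \leq \SO_8$.
\end{remark}

\end{document}
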